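# Free Malcev algebras and Malcev's speciality problem in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the free Malcev algebra of arbitrary rank in characteristic zero and prove that it embeds in the free alternative algebra. Thus there are no special Malcev identities. For an arbitrary Malcev algebra $M$, the kernel of the map to its universal alternative envelope lies in the annihilator of $M$, and it vanishes if $\dim M/M^2\le4$. An explicit nilpotent example shows that this kernel can be nonzero. No computer calculation is used.

## 1. Introduction

The ground field has characteristic zero. Put $J(a,b,c)=(ab)c+(bc)a+(ca)b$. A *Malcev algebra* is an anticommutative algebra satisfying $J(a,b,ac)=J(a,b,c)a$. It is *special* if it embeds in the commutator algebra $A^-$ of an alternative algebra $A$. Malcev [M] asked in 1955 whether every Malcev algebra is special. Shirshov asked for a basis of the free Malcev algebra (Dniester Notebook, 1.160).

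**Previous results.**

- Kornev [K] found a basis in rank three. He proved that this free algebra is special and semiprime.
- Shestakov and Zhukavets [Sh2, SZ1] determined the alternating Malcev polynomials and showed that none is a special identity.
- Filippov proved that the free algebra is not semiprime in rank at least five [F1]. He also proved that $M^2$ is special when $M$ satisfies a certain octonion identity of degree five [F2].
- Pérez-Izquierdo and Shestakov [PS] constructed envelopes for all Malcev algebras, but these need not be alternative.
- Buchnev, Filippov, Shestakov and Sverchkov announced a non-special Malcev algebra [BFSS]. I know of no published proof.

To my knowledge, neither the structure nor the speciality of the free algebra was known in any rank above three.

**New results.** Let $O$ be the seven-dimensional simple Malcev algebra. In §2.3 we define an elementary special Malcev algebra $D$, built from an exterior algebra. Let $\mathrm{Mal}(n)$ be the multilinear part of degree $n$ of the free Malcev algebra.

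**Theorem A.**

1. A Malcev polynomial that vanishes on all Lie algebras, on $O$ and on $D$ is zero. Hence the free Malcev algebra of every rank is special.
2. Let $g_m$ and $r_m$ be the dimensions of $(O^{\otimes m})^{G_2}$ and $((\mathbb C^3)^{\otimes m})^{SO_3}$. Then
$$\dim \mathrm{Mal}(n)=(n-1)!+g_{n+1}-r_{n+1}+\begin{cases}0&n\le5,\\ 6&n=6,\\ \binom{n+1}2&n\ge7.\end{cases}$$
The first values are $1,1,3,10,44,210,1112,6636$.
3. The free Malcev algebra of rank four is a subdirect product of the free Lie algebra and the free algebra of the variety generated by $O$. It is semiprime.
4. Within Malcev algebras, all identities of $O$ follow from those of degree five.

The proof identifies each summand in part 2 as an explicit representation of the symmetric group.

**Theorem B.** For every Malcev algebra $M$, the kernel of the map to its universal alternative envelope lies in $\operatorname{Ann}M=\{m:mM=0\}$. If $\dim M/M^2\le4$, then $M$ is special. The algebras $M^2$ and $M/\operatorname{Ann}M$ are always special.

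In particular, all four-generated and all perfect Malcev algebras are special. The remaining central obstruction does occur.

**Theorem C.** There is a finite-dimensional nilpotent Malcev algebra that is not special.

Priority for the existence of a non-special algebra belongs to [BFSS]. The proof in §7 is independent of that announcement.

## 2. Preliminaries

The assertions are unaffected by extension of scalars, and those about multilinear identities are linear algebra over $\mathbb Q$. We work over $\mathbb C$ in §§2–5. We pass freely, by polarization, between multilinear expressions and $GL(V)$-modules, where $V$ is the span of the variables.

### 2.1 Identities

Operators act on the right. Write $wR_a=wa$ and $\Delta(a,b)=[R_a,R_b]-R_{ab}$, so that $w\Delta(a,b)=J(w,a,b)$. By [Sa], the Malcev identity is equivalent to
$$R_{(ab)c}=R_aR_bR_c-R_cR_aR_b-R_{bc}R_a-R_bR_{ac}.\tag{1}$$
It implies
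$$2R_{J(a,b,c)}=\Delta(a,bc)+\Delta(b,ca)+\Delta(c,ab),\tag{2}$$
and it implies that $\Delta(d,e)+2R_{de}$ is a derivation. The last fact gives $[\Delta(d,e),R_c]=-R_{J(d,e,c)}-2\Delta(de,c)$, that is,
$$[\Delta(d,e),R_c]=-\tfrac12\Delta(dc,e)-\tfrac12\Delta(d,ec)-\tfrac32\Delta(de,c).\tag{3}$$
Define $\{a,b,c\}=(ab)c-\frac13J(a,b,c)$ and
$$\Pi(a,b,c)=\tfrac16\sum_{\rm perm}\pm R_aR_bR_c+\tfrac23\sum_{\rm cyc}(R_aR_{bc}+R_{bc}R_a),$$
$$\Gamma(a,b,c,d,e)=[\Pi(a,b,c),\Delta(d,e)].$$

### 2.2 Octonions

Realize $O$ as the imaginary octonions with the cross product and the invariant scalar product $\alpha(a,b)=\langle a,b\rangle$. The forms $\varphi(a,b,c)=\langle ab,c\rangle$ and $\psi(a,b,c,d)=\langle J(a,b,c),d\rangle$ are alternating. We use the following standard facts:

- $\varphi\wedge\psi\neq0$.
- Multiplication by $\varphi$ is injective on 2-forms.
- Under $G_2$, we have $\Lambda^3O=1+7+27$, $S^2O=1+27$ and $\Lambda^5O=7+14$.

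On $O$,
$$\{a,b,c\}=\langle a,c\rangle b-\langle b,c\rangle a,\qquad \Pi(a,b,c)=-3\varphi(a,b,c)\,\mathrm{id}.\tag{4}$$
The first formula is standard. For the second, note that $\Pi$ is an equivariant map $\Lambda^3O\to S^2O$. At a quaternion triple $i,j,k$, its two sums act as $-2,-4$ on the span of the triple and as $6,-6$ on its orthogonal complement. Thus $\Pi(i,j,k)=-3$. Since $i\wedge j\wedge k$ has nonzero components in both $1$ and $27$, the formula follows. The use of such scalar operators goes back to Filippov [F2].

### 2.3 The algebra $D$

For a vector space $U$, let $A_0=U\oplus\Lambda(U)$. Its only nonzero products are
$$w\cdot u=w\wedge u,\qquad u\cdot w=\omega^{(-1)^k}w\wedge u\qquad(u\in U,\ w\in\Lambda^kU),$$
where $\omega^2+\omega+1=0$. This is a version of a construction in [Sh1]. The associators $(w,a,b)$, $-(a,w,b)$ and $(a,b,w)$ all equal $w\wedge a\wedge b$, so $A_0$ is alternative.

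Let $\mathbb D=A_0\ltimes A_0^*$ be the split null extension by the dual bimodule. It has a nondegenerate symmetric associative form. The expression $\langle(a,b,c),d\rangle$ changes sign under a cyclic shift, and it vanishes unless exactly one argument is in $A_0^*$. Moving that argument to the last place shows that the expression is alternating. Hence $\mathbb D$ is alternative.

After rescaling the spaces $\Lambda^kU$, the algebra $A_0^-$ becomes $E=U\oplus\Lambda(U)$ with $wu=-uw=w\wedge u$. Likewise $\mathbb D^-$ becomes $D=E\ltimes E^*$. Except in §7, $U$ is infinite-dimensional.

### 2.4 Trees

We use the viewpoint of cyclic operads [GK]. Let $\langle\,,\rangle$ now be a formal symmetric form with $\langle ab,c\rangle=\langle a,bc\rangle$. A multilinear expression $\langle m,m'\rangle$ in $n$ variables is a trivalent tree with $n$ labelled leaves. We call $n$ its *weight*. Choosing a leaf $z$ as root writes the tree as $\langle m,z\rangle$.

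Transposition, with $R_a^*=-R_a$, turns (1) into (1) with $a,b$ interchanged. So the Malcev relations do not depend on the root. The span $\mathcal I(n)$ of trees modulo these relations is therefore an $S_n$-module, and each choice of root identifies it with $\mathrm{Mal}(n-1)$. An *ideal* of $\mathcal I$ is a family of submodules closed under substituting a product for a variable.

Let $\mathcal J\subset\mathcal I$ be the ideal of elements vanishing in the Lie quotient. It is spanned by the expressions $\psi(m_1,m_2,m_3,m_4)$. Let $N\subset\mathcal J$ consist of the elements that also vanish on $O$. **Our main task is to compute $N$.**

For $i\ne j$, define a functional $c_{ij}$ on $\mathcal I(n)$ by
$$c_{ij}\langle(\cdots(z_iz_{k_1})\cdots)z_{k_{n-2}},z_j\rangle=\operatorname{sgn}(i,k_1,\dots,k_{n-2},j).$$
It is zero on trees that cannot be put in this form up to sign. It is well defined because it records evaluation on $E$, with root $z_j$, with $z_i=1\in\Lambda(U)$ and with the other variables in $U$. Reversing the tree gives
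$$c_{ji}=\varepsilon_nc_{ij},\qquad \varepsilon_n=(-1)^{n(n+1)/2}.$$

Let $\mathcal Q_n$ be the $\binom n2$-dimensional space with generators $q_{ij}=\varepsilon_nq_{ji}$ for $i\ne j$, and with action $\pi q_{ij}=\operatorname{sgn}(\pi)q_{\pi i,\pi j}$. Then
$$\nu:\mathcal I(n)\to\mathcal Q_n,\qquad \nu(f)=\sum_{i<j}c_{ij}(f)q_{ij},$$
is equivariant. If $f$ vanishes on $D$, then $\nu(f)=0$.

### 2.5 Quoted results

Let $K$ be the ring of polynomial $G_2$-invariants of vectors in $O$. Let $P=\mathrm{Sym}(S^2V)$ and $S=\mathrm{Sym}(S^2V\oplus\Lambda^3V)$ be the polynomial rings on the symbols $\alpha$, and on the symbols $\alpha,\varphi$, respectively. Bold letters denote triples, and $\mathbf a_i$ is $(a_1,\dots,a_4)$ with $a_i$ omitted. In $S$ put
$$j(a_1,\dots,a_4;b)=\sum_i(-1)^{i-1}\alpha(a_i,b)\varphi(\mathbf a_i),$$
$$k(\mathbf a,\mathbf b)=\varphi(\mathbf a)\varphi(\mathbf b)-\det(\alpha(a_r,b_s)).$$

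- **(Q1)** [K] A Malcev polynomial in three variables that vanishes on Lie algebras and on $O$ is zero.
- **(Q2)** [W] The ring of $SO_3$-invariants of vectors is $S/(j,k)$.
- **(Q3)** [Sc] The ring $K$ is generated by $\alpha,\varphi,\psi$. The ideal of relations among these is generated in weights at most 8.
- **(Q4)** [SSW, §4] Consider the $P$-module of orthogonal covariants in dimension $m$ whose type has column lengths $c_1,c_2,\dots$, where $c_1+c_2\le m$. Its $\mathrm{Tor}_1$ and $\mathrm{Tor}_2$ are irreducible $GL(V)$-modules, with respective column lengths
$$(m+1-c_2,\ m+1-c_1,\ c_3,\dots),\qquad(m+2-c_3,\ m+1-c_1,\ c_2+1,\ c_4,\dots).$$

For $m=7$, (Q4) shows that $\mathrm{Tor}_1^P(K,\mathbb C)$ vanishes in weights at most 8. For $m=3$, it shows that the $P$-linear relations among the $j$'s are generated by one irreducible module of weight 7. Those among the $4\times4$ Gram determinants are generated by one irreducible module of weight 10.

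## 3. Low weights

Following [Sh2], we encode alternation by an odd variable $x=\sum\xi_i\otimes x_i$, where the $\xi_i$ anticommute. Put $x^{k+1}=x^kx$, $R_k=R_{x^k}$, $R=R_1$ and $T=R_2$. By (1), an element of $\mathcal I(k+2)$ alternating in $k$ given variables has the form $\langle y\Theta,z\rangle$, where $\Theta$ is a polynomial of degree $k$ in $R,T$, with $\deg T=2$. This operator algebra is studied in [SZ2]; we derive the relations that we need.

Identity (1) gives
$$R_{k+2}=R_kR^2+(-1)^kRR_kR-TR_k-(-1)^kRR_{k+1}.$$
Transposition reverses a word with $l$ letters, of which $r$ equal $R$, and multiplies it by $(-1)^{l+r(r-1)/2}$. Each $R_k$ is skew, so its symmetric part vanishes. In the following list the symmetric parts are in parentheses, and each line uses the relations obtained before it:
$$\begin{aligned}
R_3&=RT-TR,\\
R_4&=TR^2-R^2T+(2RTR-T^2),\\
R_5&=2RTR^2+2R^2TR-TR^3-R^3T-TRT+3(RTR^2-R^2TR),\\
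R_6&=TR^4+R^4T-6RTR^3+TR^2T+RTRT,\\
R_7&=R^5T-TR^5+(TR^3T-2RTR^4).
\end{aligned}$$
Thus $T^2=2RTR$, $RTR^2=R^2TR$ and $TR^3T=2RTR^4$. Expanding $T^3$ in two ways also gives $RTRT=TRTR$. The operators of degrees 5, 6 and 7 are therefore spanned as follows:
$$\begin{array}{ll}
5:&R^5,\ TR^3,\ R^3T,\ RTR^2,\ TRT;\\
6:&R^6,\ TR^4,\ R^4T,\ RTR^3,\ TR^2T,\ RTRT;\\
7:&R^7,\ TR^5,\ R^5T,\ RTR^4,\ RTRTR.
\end{array}\tag{5}$$

With all arguments equal to $x$, we have $\Delta=2R^2-T$ and $\Pi=R^3+2RT+2TR$. Since $x^2x^2=0$, applying $T^2=2RTR$ to $x$ gives $x^3x^2=0$. Also $x\Pi=-x^4$. Hence on $O$, with $\varphi=\varphi(x,x,x)$,
$$x^{k+3}=\pm3\varphi x^k,\qquad \langle x^6,x\rangle\ne0.\tag{6}$$

**Lemma 1.** For $n=7,8,9$, the subspace of $N(n)$ alternating in $n-2$ given variables has dimension at most $2,4,3$, respectively.

*Proof.* Vanishing on Lie algebras imposes one condition on each line of (5), since $R^k\ne0$ there. The operators $R_5$, $\Pi\Delta$, $R_6$ and $R_6R$ vanish on Lie algebras. On $O$, the first two are nonzero multiples of $\varphi T$ and $\varphi\Delta$, which are independent. The last two are nonzero on $O$, because the trace of $R_6R$ is a nonzero multiple of $\langle x^6,x\rangle$. ∎

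**Lemma 2.** We have $N(n)=0$ for $n\le6$. The module $N(7)$ is irreducible of type $(2,1^5)$, and $\nu$ is injective on it. It is generated by $\langle y\Gamma,z\rangle$, and $\Gamma$ is alternating in its five arguments.

*Proof.* By (Q1), the restriction of $N(n)$ to $S_{n-1}$ contains no diagram with at most three rows. For $n\le7$, the branching rule then forces every constituent of $N(n)$ to have at least five rows. This settles $n\le4$. For $n=5,6$, such a constituent contains a vector alternating in $n-1$ variables. That vector is a multiple of $\langle x^{n-1},z\rangle$, which is nonzero on $O$ by (6). So $N(5)=N(6)=0$.

By (4), $\langle y\Gamma,z\rangle\in N(7)$. It is symmetric in $y,z$, because $\Pi$ is symmetric and $\Delta$ is skew. Our relations give $\Gamma(x,x,x,x,x)=5[T,R^3]$. This is nonzero on $E$, where $R^3T=0\ne TR^3$.

The constituents generated by this alternated element are among $(3,1^4)$ and $(2,1^5)$. Only the second occurs in $\mathcal Q_7$, so it occurs in $N(7)$ and is detected by $\nu$. It contributes 2 to the dimension in Lemma 1, so there is no other constituent. Finally, the vectors of $(2,1^5)$ fixed by a transposition form a line, and they alternate in the other five variables. ∎

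## 4. The octonion part

**Proposition 3.** The ideal $N$ is generated by $N(7)$. Evaluation identifies $\mathcal J/N$ with the kernel of the surjection from $K$ to the $SO_3$-invariants given by restriction to imaginary quaternions.

In this section we work modulo the ideal generated by $N(7)$, and we write $\bar{\mathcal J}$ for the image of $\mathcal J$. The map $\bar{\mathcal J}\to K$ is injective in weights at most 7. We must prove that it is injective in all weights.

### Step 1. Scalar products act on $\bar{\mathcal J}$

There is an element $\sigma(a,c;b,d,e,f)\in\mathcal J(6)$ with value $\alpha(a,c)\psi(b,d,e,f)$. Indeed, evaluating $\psi(\{a,b,c\},d,e,f)$ shows that this product is symmetric in $a,b$ modulo the image of $\mathcal J(6)$. It is likewise symmetric in $a,d$, while it is skew in $b,d$. So it lies in that image.

For a multilinear formal sum $f=\sum\psi(m_1,\dots,m_4)$, put $\alpha(a,c)f=\sum\sigma(a,c;m_1,\dots,m_4)$. For every variable $z$ of $f$,
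$$f|_{z\to\{a,b,c\}}=\alpha(a,c)f|_{z\to b}-\alpha(b,c)f|_{z\to a}.\tag{7}$$
If $z$ is itself one of the $m_i$, this is an instance of an identity of weight 6. In general, (2) rewrites $\psi(uv,p,q,r)$ as a combination of terms $\psi(u,\cdot,\cdot,\cdot)$. The same rule holds for $\sigma(a,c;\cdot)$, by injectivity in weight 7. Repeated use of the rule reduces (7) to the first case.

Suppose that $f=0$ in $\bar{\mathcal J}$. Then (7) shows that $\alpha(a,c)f$ is symmetric in all its variables. The symmetrization of a tree with at least three leaves is zero, so $\alpha(a,c)f=0$. Thus $\alpha(a,c)$ is a well-defined operator on $\bar{\mathcal J}$, and it commutes with substitutions in $f$.

These operators commute with each other. To see this, apply $\alpha(a',c')$ to (7), and compare the result with (7) for $\alpha(a',c')f$. It follows that $[\alpha(a,c),\alpha(a',c')]f$ is symmetric in the variables of $f$. We may therefore replace $f$ by its symmetrization, which is zero.

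By substitution, $\alpha(p,q)$ is defined for monomials $p,q$. Injectivity in weight 7 gives $\alpha(ab,c)=\alpha(a,bc)$. Hence every tree $\langle p,q\rangle$ acts on $\bar{\mathcal J}$, compatibly with substitution and with evaluation in $K$. Applying (7) to $\alpha(z,d)f$ yields
$$\alpha(\{a,b,c\},d)=\alpha(a,c)\alpha(b,d)-\alpha(b,c)\alpha(a,d).\tag{8}$$

Finally, $u\cdot v=v\cdot u$ for $u,v\in\bar{\mathcal J}$. Indeed, if $w,w'$ are Jacobians, apply (7) to both sides of $\langle\{w',b,a\},w\rangle=\langle\{w,a,b\},w'\rangle$. This gives $\alpha(w',a)\langle w,b\rangle=\alpha(w,b)\langle w',a\rangle$.

### Step 2. A commutative ring

By Step 1, $B=S\oplus\bar{\mathcal J}$ is a commutative associative ring with ideal $\bar{\mathcal J}$, and evaluation is a homomorphism $B\to K$. Substitution of products extends to $B$ by the rules
$$\alpha(de,a)=\varphi(d,e,a),$$
$$\varphi(de,a,b)=\alpha(d,a)\alpha(e,b)-\alpha(e,a)\alpha(d,b)+\tfrac13\psi(d,e,a,b).$$
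By (8), substitution is compatible with multiplication.

The elements $\langle\{a,b,c\},de\rangle$ span $\mathcal I(5)$. Indeed, modulo them, $\langle(ab)c,de\rangle=-\langle(de)c,ab\rangle$ alternates in $a,b,c$ and in $c,d,e$. It thus alternates in all five variables, yet changes sign under an even permutation, so it is zero. By (8), each element of $\mathcal I(5)$ therefore acts as an element of $S$ with the same value in $K$.

For a nonzero element of $\bar{\mathcal J}(5)$, that element of $S$ is a nonzero combination of $j$'s, by (Q2). The $j$'s span an irreducible module. So each $j$ has a lift $\hat\jmath\in j+\bar{\mathcal J}$ that vanishes in $K$ and annihilates $\bar{\mathcal J}$. The element
$$\hat k((d,e,b),\mathbf c)=\hat\jmath(de,\mathbf c;b)$$
is a lift of $k$ with the same two properties. Hence $\mathfrak a=S\hat\jmath+S\hat k$ is an ideal of $B$. From (Q2) we obtain:

> (∗) In weights at most 7, $\mathfrak a=\ker(B\to K)$, and an element of this kernel is determined by its component in $S$.

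In particular, $\hat\jmath$ and $\hat k$ have the same symmetries as $j$ and $k$, and $\mathfrak a$ is closed under substitution.

### Step 3. $\mathfrak a\cap\bar{\mathcal J}=0$

The element
$$\hat d(a_1,\dots,a_4;b,\mathbf c)=\varphi(\mathbf c)\hat\jmath(a_1,\dots,a_4;b)-\sum_i(-1)^{i-1}\alpha(a_i,b)\hat k(\mathbf a_i,\mathbf c)$$
lifts the $4\times4$ Gram determinant. Write $a_{(i)}$ for $(a_0,\dots,a_4)$ with $a_i$ omitted. By (∗),
$$\sum_{i=0}^4(-1)^i\alpha(a_i,b)\hat\jmath(a_{(i)};b)=0.\tag{9}$$
Substituting $a_0=de$ gives $\hat d(a_1,\dots,a_4;b,d,e,b)=0$. So $\hat d$ alternates in each group of four arguments. Its alternation over $a_1,\dots,a_4,b$ is zero. It therefore spans the irreducible module of type $(2^4)$, as the determinant does. Moreover,
$$\sum_{i=0}^4(-1)^i\alpha(a_i,b)\hat d(a_{(i)};b,\mathbf c)=0,\tag{10}$$
because the $\hat\jmath$ terms vanish by (9) and the $\hat k$ terms cancel in pairs.

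Equations (9) and (10) lift nonzero $P$-linear relations of weights 7 and 10. By (Q4), these generate all such relations. Hence
$$\mathfrak a_1=P\hat\jmath+P\hat d\quad\text{projects injectively to }S.\tag{11}$$

Next we show that
$$X(\mathbf a,\mathbf b,\mathbf c):=\varphi(\mathbf a)\hat k(\mathbf b,\mathbf c)-\varphi(\mathbf b)\hat k(\mathbf a,\mathbf c)\in P\hat\jmath.\tag{12}$$
By (∗), substituting a product in $\hat k$ gives an element of $P\hat\jmath$. So for $\mathbf b=(d,e,b)$ we have $X\equiv\hat d(de,\mathbf c;b,\mathbf a)$ modulo $P\hat\jmath$. This class alternates in $d,e,b$ and in $b,\mathbf a$, hence in all six of these variables. It can thus be written $\operatorname{sgn}(\mathbf a,\mathbf b,\mathbf c)Y(\mathbf c)$, where $Y$ depends only on a three-element subset of the nine variables.

The cyclic sum of $X$ is zero, so $Y(\mathbf a)+Y(\mathbf b)+Y(\mathbf c)=0$ for every partition into triples. Therefore $Y(a\cup p)-Y(a'\cup p)$ takes the same value on disjoint pairs $p$, and so on all pairs avoiding $a,a'$. Hence $Y(\mathbf c)=\sum_{c\in\mathbf c}y_c$, and the only possible constituents are $(1^9)$ and $(2,1^7)$. But in the seven variables other than $d,e$, the element $\hat d(de,\mathbf c;b,\mathbf a)$ has type $(2,2,2,1)$. Neither diagram contains this one. So $Y=0$, which proves (12).

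Let $S_{\le m}$ consist of the elements of degree at most $m$ in the symbols $\varphi$. Then
$$S_{\le m}\hat\jmath\subset\mathfrak a_1+S_{\le m-1}\hat k.\tag{13}$$
For $m\le1$, this follows from the definition of $\hat d$. For larger $m$, use induction, the formula $\varphi\varphi=\det+k$, and the equalities $k\hat\jmath=\hat k\hat\jmath=j\hat k$.

Now let $f\in\mathfrak a\cap\bar{\mathcal J}$. By (13), $f\in\mathfrak a_1+S_{\le m}\hat k$ for some $m\ge0$. Its $S$-component is zero, so the top coefficients of $\hat k$ give a relation among the quadratic monomials $\varphi\varphi$. Such relations are generated by the evident linear ones, whose lifts are the elements $X$. By (12) and (13), $f\in\mathfrak a_1+S_{\le m-1}\hat k$. Descending on $m$ gives $f\in\mathfrak a_1$, and (11) gives $f=0$.

### Step 4. $B/\mathfrak a=K$

The ring $\hat K=B/\mathfrak a$ contains $\bar{\mathcal J}$, with quotient $S/(j,k)$. The surjection $\hat K\to K$ is bijective in weights at most 7. In particular, the weight 5 part of $\hat K$ is spanned by products $\alpha\varphi$. So the subring generated by $\alpha,\varphi,\psi$ is closed under substitution, and it is therefore all of $\hat K$.

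There is only one $G_2$-invariant, up to scale, on $\Lambda^5O\otimes O$. Hence, for some constant $\lambda$,
$$\sum_{i=0}^4(-1)^i\alpha(a_i,b)\psi(a_{(i)})=\lambda\operatorname{Alt}_{a_0,\dots,a_4}\varphi(b,a_0,a_1)\varphi(a_2,a_3,a_4).$$
This relation has weight 6, so it holds in $\hat K$. Substitute $a_0=J(p,q,r)$. Every term except $\psi(p,q,r,b)\psi(a_1,\dots,a_4)$ then has a factor of weight 2 or 5. Thus all products $\psi\psi$ lie in $P^+\hat K$, where $P^+$ is the augmentation ideal. It follows that $\hat K/P^+\hat K$ vanishes in weight 8.

The weight 8 part of $\ker(\hat K\to K)$ is consequently a quotient of the weight 8 part of $\mathrm{Tor}_1^P(K,\mathbb C)$, which is zero. By (Q3), all defining relations of $K$ now hold in $\hat K$. So $\hat K=K$, and Proposition 3 follows. ∎

## 5. The ideal $N$

**Proposition 4.** For $n\ge8$, the map $\nu:N(n)\to\mathcal Q_n$ is bijective.

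### 5.1 A lemma on indices

Indices within a formula are distinct, and functions take values in a vector space. A function $\gamma(ab)$ of unordered pairs is *additive* if $\gamma(ab)=e(a)+e(b)$. This is equivalent to
$$\gamma(ac)-\gamma(ad)=\gamma(bc)-\gamma(bd).$$
On three or more indices, $e$ is unique.

A *cocycle* is a skew function $h(a,b)$ with $h(a,b)+h(b,c)+h(c,a)=0$. Averaging over the second index writes it canonically as $F(a)-F(b)$.

**Lemma 5.** Let $r(cd|a)$ be symmetric in $c,d$, on a set of at least seven indices.

(a) If every difference $r(cd|a)-r(cd|a')$ is additive in $cd$, then $r(cd|a)=Z(cd)+\kappa(c,a)+\kappa(d,a)$ for some $Z,\kappa$.

(b) If $\varepsilon=\pm1$ and
$$r(cd|a)+r(cd|b)=\varepsilon\,\big(r(ab|c)+r(ab|d)\big),\tag{14}$$
then $r(cd|a)=\kappa(c,a)+\kappa(d,a)$, with $\kappa(a,c)=\varepsilon\kappa(c,a)$.

*Proof.* (a) Write the difference as $e(c;a,a')+e(d;a,a')$. By uniqueness, $e(c;\cdot,\cdot)$ is a cocycle, say $\kappa(c,a)-\kappa(c,a')$. Then $r(cd|a)-\kappa(c,a)-\kappa(d,a)$ is independent of $a$.

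(b) Subtract (14) for $a'$ from (14) for $a$. This proves the hypothesis of (a), since additivity is tested on four indices and a spare index $b$ remains. Substituting the conclusion of (a) in (14) shows that $Z$ is additive, so it can be absorbed into $\kappa$. Then the sum of $\kappa(i,j)-\varepsilon\kappa(j,i)$ over $i\in\{c,d\}$, $j\in\{a,b\}$ is zero. Applying uniqueness twice finishes the proof. ∎

All these constructions commute with permutations of the indices.

### 5.2 Substitution

Call a family $f_I\in\mathcal I(n)$, labelled by tuples of slots, *equivariant* if $\pi f_I=\operatorname{sgn}(\pi)f_{\pi I}$. For such a family put
$$f_I^{ab}=\operatorname{sgn}(a,b,k_1,\dots,k_{n-1})\,f_I(z_az_b,z_{k_1},\dots,z_{k_{n-1}}).$$
Here the slots are renamed $*,k_1,\dots,k_{n-1}$. The result is symmetric in $a,b$ and independent of the order of the $k$'s. The definition of $\nu$ gives the substitution rules
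$$q_{*j}^{ab}=q_{aj}+q_{bj},\qquad q_{ij}^{ab}=0\quad(i,j\ne*).\tag{15}$$

If products $z_az_b$ and $z_cz_d$ are put in two different slots, the two orders of substitution differ by a sign. This is because exchanging the slots is odd, while exchanging the blocks $ab$ and $cd$ is even. We call this the *exchange rule*.

By Proposition 3, $N(n+1)$ is spanned by substitutions in $N(n)$ for $n\ge7$. Let $N'(n)$ be the submodule of $N(n)$ generated by elements alternating in $n-2$ variables. Every equivariant family in $N(n)$ with at most two indices lies in $N'(n)$.

By Lemma 2, $N(7)$ is spanned by an equivariant family $G_w$ with
$$\sum_wG_w=0,\qquad \nu(G_w-G_z)=\sum_{i\ne w,z}(q_{wi}-q_{zi}).$$
The element $\langle z_w\Gamma,z_z\rangle$ is a nonzero multiple of $G_w-G_z$. By (15),
$$\begin{aligned}\nu(G_w^{ab}-G_z^{ab})&=q_{aw}+q_{bw}-q_{az}-q_{bz},\\ \nu(G_*^{ab}-G_w^{ab})&=\sum_{i\ne a,b,w}(q_{ai}+q_{bi}).\end{aligned}\tag{16}$$
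The first elements span the hyperplane of coefficient sum zero in $\mathcal Q_8$, and the second lie outside it. So $\nu$ is onto for $n=8$, and by (15) it is onto for all $n\ge8$.

The subspaces of $\mathcal Q_8$ and $\mathcal Q_9$ alternating in $n-2$ given variables have dimensions 4 and 3. By Lemma 1, $\nu$ is therefore injective on $N'(8)$ and $N'(9)$. In these two weights it remains to prove $N=N'$.

### 5.3 Weight 8

The identity
$$[\Pi(c,q,r),R_c]=\Pi(c,qc,r)+\Pi(c,q,rc)$$
holds on Lie algebras, and both sides vanish on $O$. It holds in general because $N(6)=0$.

For $v\in\{q,r,d,e\}$, let $t_v$ be $\Gamma(c,q,r,d,e)$ with $v$ replaced by $vc$. The Jacobi identity for operators, (3), and the alternation of $\Gamma$ give
$$[\Gamma(c,q,r,d,e),R_c]=t_q+t_r-\tfrac12(t_d+t_e).$$
The left side alternates in $q,r,d,e$. Interchanging $r$ and $d$ therefore gives $t_r=t_d$. Polarized in $c$, this equality says that $G_w^{ab}-G_z^{ab}$ is additive in $ab$.

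By Lemma 5(a), each $G_w^{ab}$ with $w\ne*$ lies in $N'(8)$. These elements span $N(8)$, since $\sum G_w=0$. This settles weight 8.

Whenever $\nu$ is known to be bijective, write $Q_{ij}=\nu^{-1}(q_{ij})\in N(n)$.

### 5.4 Weight 9

Using $Q_{ij}\in N(8)$, put $y(cd|aw)=Q_{aw}^{cd}$ and $r(cd|a)=Q_{*a}^{cd}$. These elements span $N(9)$.

Put two products in $G_w-G_z$, in slots other than $w,z$. By (16) and the exchange rule, $y(cd|aw)-y(cd|az)$ satisfies (14) with $\varepsilon=-1$ on the other seven indices. The function $\kappa$ supplied by Lemma 5(b) is, by uniqueness, a cocycle in $w,z$. Therefore
$$y(cd|aw)=p^w_{ca}+p^w_{da}+u(cd|a),\qquad p^w_{ca}=-p^w_{ac},$$
for some functions $p,u$.

Since $y$ is symmetric in $a,w$, uniqueness shows that $p^w_{ca}-p^a_{cw}$ is a cocycle in $a,w$. Write it as $F(c,w)-F(c,a)$. Then $h(c;aw)=p^w_{ca}+F(c,a)$ is symmetric in $a,w$, and
$$h(c;aw)+h(a;cw)=F(c,a)+F(a,c)=:s(ca).$$
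Hence $2h(c;aw)=s(ca)+s(cw)-s(aw)\in N'(9)$. The difference $y(cd|aw)-h(c;aw)-h(d;aw)$ is independent of $w$ and symmetric in $a,w$, so it depends only on $cd$. Thus $y\in N'(9)$.

Now put two products in $G_z-G_w$, one in slot $z$ and one outside $w,z$. By (16) and the exchange rule, $r$ satisfies (14) with $\varepsilon=-1$, modulo the $y$'s. Apply Lemma 5(b) in $N(9)/N'(9)$. This quotient has no nonzero vector alternating in seven variables, so $r\in N'(9)$. This settles weight 9.

### 5.5 Higher weights

Let $n\ge9$, and suppose that $\nu$ is bijective in weights $n-1$ and $n$. Then (15) holds for the elements $Q$ of weight $n-1$.

Each $Q_{aj}$ of weight $n$ vanishes when a product is put in a slot $l\ne a,j$. To see this, choose $b,b'\notin\{a,j,l\}$ and write
$$2Q_{aj}=Q_{*j}^{ab}+Q_{*j}^{ab'}-Q_{*j}^{bb'}.$$
The right side involves only $Q$'s of weight $n-1$, which have this vanishing property.

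So $N(n+1)$ is spanned by $r(cd|a)=Q_{*a}^{cd}$, where $Q$ has weight $n$. Put products in both distinguished slots of a $Q$ of weight $n-1$. The exchange rule gives (14) with $\varepsilon=-\varepsilon_{n-1}=\varepsilon_{n+1}$. Lemma 5(b) yields $\dim N(n+1)\le\binom{n+1}2$. Since $\nu$ is onto, Proposition 4 follows. ∎

### 5.6 Proof of Theorem A

The map $\nu$ is injective on $N$, so no nonzero element of $N$ vanishes on $D$. Lie algebras, $O$ and $D$ are all special. This proves part 1.

Part 2 follows from the filtration $N\subset\mathcal J\subset\mathcal I$, using Lemma 2 and Propositions 3 and 4.

Every $S_{n-1}$-constituent of $N(n)$ has at least five rows, so $N$ vanishes in rank four. This gives the subdirect decomposition in part 3. The free Lie algebra of rank four is prime. So is the algebra of four generic elements of $O$, since it spans a simple algebra over the field of rational functions. Hence their subdirect product is semiprime.

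For part 4, the Lie identities of $\mathfrak{sl}_2$ follow from those of degree five [R]. By Proposition 3, these lift to identities of $O$ of degree five. Modulo their consequences, every identity of $O$ lies in $N$. Finally, $N$ is generated by $\Gamma$, which is a consequence of the degree five identity $[\Pi(a,b,c),R_d]=0$ of $O$. ∎

## 6. Proof of Theorem B

Take $Q_{ij}\in N(n)$ with $n\ge8$, and choose a root other than $i,j$. This gives a Malcev polynomial. Let $C(M)$ be the span of the values of all such polynomials on $M$.

By (15), substituting a product at the root gives zero, so $C(M)\subset\operatorname{Ann}M$. Each polynomial also alternates in $n-3\ge5$ arguments, and it vanishes when any of those arguments is a product. Consequently $C(M)=0$ if $\dim M/M^2\le4$, and always $C(M^2)=C(M/\operatorname{Ann}M)=0$. It suffices to prove that the kernel in Theorem B lies in $C(M)$.

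Write $\circ$ for the Jordan product in an alternative algebra. Commutation with an element is a derivation of $\circ$, and the Jordan associator is a linear combination of double commutators [ZSSS]. This has the following consequence.

> (∗∗) An alternative algebra generated by a Malcev subalgebra is spanned by Jordan monomials in it. Reordering or rebracketing $k$ factors changes a monomial by Jordan monomials of length $k-2$. The new factors are Malcev monomials in the old ones, each old factor being used once.

Write $M=\mathfrak F/I$, where $\mathfrak F$ is free on $X_0\sqcup X_1$. Choose $X_0$ to map to a basis of $M/M^2$, and $X_1$ to map into $M^2$. By Theorem A, $\mathfrak F$ lies in the free alternative algebra $A$. Let $(I)$ be the ideal of $A$ generated by $I$, and let $f\in\mathfrak F\cap(I)$. We must show that the image of $f$ in $M$ lies in $C(M)$.

**Removing generators.** Put $\mathfrak F'=\operatorname{span}X_1+\mathfrak F^2$, which contains $I$. For $x\in X_0$, let $\partial_x$ be the derivation of the unital hull of $A$ that sends $x$ to 1 and the other generators to 0. It kills $\mathfrak F'$ and preserves $(I)$. So the scalar $\partial_xf$ is zero.

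By (∗∗), $f$ is a sum of terms $x_1\circ(\cdots\circ(x_k\circ c))$. Here the $x_i\in X_0$ are in a fixed order, and $c$ is a combination of Jordan monomials in $\mathfrak F'$, each with a factor in $I$. Applying $\partial_{x_1}\cdots\partial_{x_k}$ for maximal $k>0$ shows that the corresponding $c$ is zero. So only the term with $k=0$ remains.

Now replace each generator in $X_1$ by an element of $\mathfrak F^2$ with the same image in $M$. This endomorphism preserves $I$ and does not change the image of $f$. We may therefore assume that all factors lie in $\mathfrak F^2$. The antiautomorphism negating the generators acts on monomials of length $k$ by $(-1)^k$, so we may also assume that all lengths are odd.

**The Lie quotient.** Let $\mathfrak J=J(\mathfrak F,\mathfrak F,\mathfrak F)$. Choose an ordered basis of $\mathfrak F^2$ that contains bases of both $I\cap\mathfrak F^2$ and $\mathfrak J$. By (∗∗), write $f$ as a combination of distinct ordered left-normed Jordan monomials in this basis, each of odd length and with a factor in $I$. Subtract the terms of length one, which lie in $I$.

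Apply the Poincaré–Birkhoff–Witt theorem in the free associative quotient of $A$. It shows that every remaining monomial has a factor in $\mathfrak J$, and hence that $f\in\mathfrak J$. Also $f$ vanishes on $E$, since a product of two commutators in $A_0$ is zero.

**The octonion quotient.** On the octonions, each remaining monomial is a constant multiple of
$$\langle u_1,v_1\rangle\cdots\langle u_k,v_k\rangle\,w,\qquad k\ge1.\tag{17}$$
Order the pairs so that a chosen factor from $I$ is $w$ or one of the $v_i$. Replace each scalar $\langle u,v\rangle$ by an operator with the same value on $O$, as follows.

- If $u=\sum J(a,b,c)\in\mathfrak J$, use $\sum\Psi(a,b,c,v)$, where $\langle y\Psi(a,b,c,v),z\rangle=\sigma(y,z;a,b,c,v)$.
- Otherwise write $u=\sum ab$, and use $-\frac13\sum\Pi(a,b,v)$.

Applying these operators to $w$ gives an element of $I\cap\mathfrak J$ with value (17). It vanishes on $E$, because $w$ and the $v_i$ take values in the abelian ideal $\Lambda(U)$.

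Summing, we find $f'\in I\cap\mathfrak J$ such that $f-f'$ vanishes on Lie algebras, on $O$ and on $E$. Each of its multilinearizations lies in some $N(n)$ and satisfies $c_{in}=0$ for all $i$, where $n$ is the root.

For $n=7$, write this element as $\sum a_iG_i$ with $\sum a_i=0$. The conditions $a_i+a_7=0$ force it to vanish. For $n\ge8$, it is a combination of the $Q_{ij}$ with $i,j\ne n$. So the image of $f$ lies in $C(M)$. ∎

## 7. Proof of Theorem C

**The construction.** It is defined over $\mathbb Q$. Let $b_1,\dots,b_4$ be generic elements of $O$. Let $\mathcal R_0$ be the polynomial ring in their coordinates, truncated above degree 4, and put $\mathcal R=\mathcal R_0[t]/(t^{26})$.

Let $U$ have basis $e_1,\dots,e_4,y_1,\dots,y_4,u$. Write $e_i'$ for the copy of $e_i$ in $\Lambda^1U$. Let $s\in\Lambda(U)^*\subset D$ be the coefficient of the top exterior monomial.

Let $L\subset(O\otimes\mathcal R)\times D$ be the subalgebra generated by
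$$O\otimes t\mathcal R,\qquad y_1,\dots,y_4\in U,\qquad s,\qquad x_i=(b_i,\ e_i+e_i').$$
It is finite-dimensional, nilpotent and special. Fix $0\ne v\in O$ and put
$$w_1=vt^{25},\qquad w_2=(((sy_1)y_2)y_3)y_4,\qquad w=w_1+w_2.$$
We show that the quotient of $L$ by the Malcev ideal generated by $w$ is not special.

The algebra $D$ is graded by $\mathbb Z^9$, and the $D$-components of $x_i,y_i,s$ have independent degrees. Its subspace $U^*$ is central. Since $u$ occurs in no generator other than $s$, elements of $L$ can have a $U^*$-component only in the multidegree of $sx_1\cdots x_4y_1\cdots y_4$.

**Relations in the envelope.** In the universal alternative envelope of $L$, write Jordan products with a dot. By (∗∗), a product of three elements of $L$ is symmetric modulo $L$. The alternative identity $[a,b]\circ(a,b,c)=0$ [ZSSS] gives $(ab)\cdot J(a,b,c)=0$. Its polarization says that
$$(ab)\cdot J(c,d,e)+(cd)\cdot J(a,b,e)\quad\text{alternates in }a,b,c,d.\tag{18}$$
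We claim that $(x_ix_j)\cdot(x_kx_l)\cdot w\equiv0$ modulo $L$.

*The term $w_1$.* Let $p,q,r\in O$, let $\rho,\rho'\in\mathcal R_0$, and let $2\le m<n$. Polarize $(ab)\cdot J(a,b,c)=0$ in $a$. Use the two values $pt$ and $p\rho t$ for $a$, with $b=qt^{m-1}$ and $c=r\rho't^{n-m}$. One of the two terms is an instance of the unpolarized identity, with $c$ replaced by $\rho c$. So the other term vanishes:
$$(pq)\rho t^m\cdot J(p,q,r)\rho't^n=0.$$
The tensors $pq\otimes J(p,q,r)$ span the traceless part of $O\otimes O$, because the compact group $G_2$ is transitive on orthonormal pairs. Hence $p\rho t^m\cdot q\rho't^n$ depends on $p,q$ only through $\langle p,q\rangle$.

A trilinear map on $O$ that factors both through the contraction of its first two arguments and through that of its last two is zero. So a product of three elements with distinct $t$-degrees, all at least 2, vanishes modulo $L$.

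Since $O=J(O,O,O)$, we may use (18) with $c,d\in Ot^h$. It rewrites $(x_ix_j)\cdot p\rho t^n$, for $n>2h$, as a sum of products with $t$-degrees $(h,n-h)$ or $(2h,n-2h)$. Apply this first with $h=2$, and then to the second factor with $h=5$. The resulting three degrees lie in $\{2,4\}$, $\{5,10\}$ and $[11,25]$. This proves the claim for $w_1$.

*The term $w_2$.* Let $Y$ be the span of the $y_i$, and put $W_1=LY$ and $W_2=W_1Y$. For $y,y'\in Y$ we have $yy'=0$ and $J(m,y,y')=2(my)y'$. Applying (18) to $(m,y,m',y',y'')$, and interchanging $y$ and $m'$, gives
$$(py'')\cdot q=-p\cdot(qy'')\qquad(p,q\in W_1).$$
Moving $y''$ once around three factors changes the sign. Hence $W_1\cdot W_1\cdot W_2\equiv0$.

Let $m$ be $s$ or some $sx_l$, and write $my^k$ for any left-normed product of $m$ with $k$ elements of $Y$. For $k\ge2$, use (18) with $a=x_i$, $b=x_j$ and $c,d\in Y$. No $U^*$-terms occur in these multidegrees, and we obtain
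$$(x_ix_j)\cdot my^k\in W_1\cdot(mx_i)y^{k-1}+W_1\cdot(mx_j)y^{k-1}.$$
Applying this twice puts $(x_ix_j)\cdot(x_kx_l)\cdot w_2$ in $W_1\cdot W_1\cdot W_2$ modulo $L$. The claim follows.

**An element that dies in every envelope.** Let $f$ be the alternation over $x_1,\dots,x_4$ of $((x_1x_2)\cdot(x_3x_4))\cdot w$. We have shown that $f\in L$. Evaluate it in the product of the octonions over $\mathcal R$ with $\mathbb D$. The ideal $\Lambda(U)\oplus A_0^*$ of $\mathbb D$ has cube zero, so
$$f=\big(\lambda\,\psi(b_1,\dots,b_4)\,vt^{25},\ 0\big),\qquad\lambda\ne0.$$
By its definition, $f$ dies in every alternative envelope of the quotient of $L$ by $w$. It remains to show that $f$ is not in the Malcev ideal generated by $w$.

Suppose that $f=w\Theta$ for a multiplication operator $\Theta$. By the gradings on the two components, we may keep only the part of $\Theta$ that is multilinear in $x_1,\dots,x_4$ and involves no other generator. Then $w_2\Theta=0$. Moreover, $\Theta$ acts as $\lambda\psi$ on $v$, and hence on all of $O$ by $G_2$-equivariance. Both conditions survive alternation in the $x_i$. So we may take $\Theta$ to be a polynomial of degree 4 in $R,T$.

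Since $N(6)=0$, such polynomials that vanish on $O$ are determined by their Lie specialization $T=2R^2$. They are therefore multiples of $\Pi R+R\Pi$. By (4),
$$\Theta=\mu\,\Pi(x^2,x,x)+\beta(\Pi R+R\Pi),\qquad\mu\neq0.$$
The relations of §3 give $\Pi(x^2,x,x)=5RTR-TR^2-R^2T$.

Modulo $U^*$, we have $w_2\Theta=2\beta w_2R^4$, and $w_2R^4\not\equiv0$. So $\beta=0$. Then $w_2\Theta=-\mu(w_2R^2)x^2$. The $D$-component of $x_ix_j$ is $2e_i\wedge e_j$, so the pairing of this element with $u$ is a nonzero multiple of the value of $s$ on the top monomial. This contradicts $w_2\Theta=0$. ∎
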